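\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On complex singularities and the exponential spectrum\\ of the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The energy spectrum of a smooth periodic solution of the Navier-Stokes equations decays at least exponentially. It has long been expected that it decays no faster, so that real flows have singularities in the complex domain. We prove this in every dimension $d\ge2$, for almost every real trigonometric polynomial of sufficiently high degree taken as initial datum, at almost every time of existence. The averaged tail of the spectrum lies between two exponentials at all large wave numbers. The same holds with hyperviscosity of any integer order. The proof locates a positive, non-explosive cascade of Le Jan-Sznitman type inside the Navier-Stokes equations, and carries its lower bounds to real data by subharmonicity. We also obtain complex singularities for almost every Taylor-Green vortex, finite-time blowup for a complex multiple of almost every real datum, and the logarithmic short-time law for the analyticity strip of the Euler equations, in an averaged form.
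\end{abstract}

\noindent\textbf{AMS subject classification.} 35Q30, 35Q31, 35A20, 35B44, 60J80.

\section{Introduction}

This paper is about the high-frequency tail of an incompressible flow. Upper bounds on the tail can be proved after replacing every Fourier coefficient by its modulus. Lower bounds cannot, because the nonlinear term has no sign and vanishes altogether on some flows. We show that stochastic cascades, which have mostly served to bound Navier-Stokes solutions from above, also bound them from below.

Let $d\ge2$ and let $\T$ be the rectangular torus with frequency lattice $a_1\Z\times\dots\times a_d\Z$. We study mean-zero solutions of
\begin{equation}\label{NS}\tag{NS}
\partial_tu+\nu(-\Delta)^\alpha u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u(\cdot,0)=u_0
\end{equation}
on $\T$. Here $\alpha$ is a positive integer, with $\alpha=1$ giving the Navier-Stokes equations. We assume $\nu>0$, except in Section~\ref{euler}. For a field $u=\sum_kv(k)e^{ik\cdot x}$, put
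\begin{equation}\label{tail}
E_K(u)=\sum_{|k|_\infty>K}|v(k)|^2,\qquad \rho(u)=\liminf_{K\to\infty}\frac{-\log E_K(u)}{2K}.
\end{equation}
Thus $E_K$ is the energy beyond wave number $K$, and $\rho$ is the width of the largest strip $\{|\Im x|_1<\rho\}$ to which $u$ extends holomorphically. Either $\rho=\infty$ and $u$ is entire, or $u$ has a \emph{complex singularity}.

An exponential fall-off of the spectrum was anticipated by von Neumann \cite{vN} and by Kraichnan \cite{Kr}, and was related to complex singularities by Frisch and Morf \cite{FM}. Measuring $\rho(u(t))$ is a standard numerical technique \cite{SSF,Br}. On the rigorous side, Foias and Temam \cite{FT} proved that $\rho(u(t))>0$ for strong solutions, and their lower bound on $\rho$ has been refined many times, see e.g.\ \cite{DT,HS,CGZ}. The opposite inequality, $\rho(u(t))<\infty$, has rested on numerical evidence. We refer to Bardos, Frisch, Pauls, Ray and Titi \cite{BFPRT} for an account of the question, including the hyperviscous case. The question is a nonlinear one, since the heat flow makes every datum entire. Its answer also depends on the dissipation: by \cite{BFPRT}, all solutions are entire if the symbol $|k|^{2\alpha}$ is replaced by one that grows exponentially.

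The closest rigorous result that we know is due to Li and Sinai \cite{LS}. By a renormalization argument with a numerical component, they obtained blowup in $\R^3$ for certain complex-valued data. The real blowup results announced recently (see the introduction of \cite{GYSHA}) concern special solutions at a singular time. To our knowledge, no real solution of \eqref{NS} with $\nu>0$ was known to have a complex singularity at a positive time at which it is smooth.

Our first goal is to show that almost all of them do (Theorem~\ref{main}). Let $u_0$ range over the real divergence-free trigonometric polynomials of any fixed, sufficiently high degree. We prove that
\[0<\rho(u(t))<\infty\]
for almost every $u_0$ and almost every time $t$ in the interval of existence. Moreover, the average $\langle\cdot\rangle$ over any compact set of such pairs $(u_0,t)$ with positive measure satisfies
\[e^{-CK}\le\langle E_K\rangle\le e^{-cK}\qquad\text{for all large }K.\]
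Some data have to be excluded, since shear flows and Beltrami flows remain entire.

The method comes from the work of Dascaliuc, Pham and Thomann \cite{DPT} on the stochastic cascades of Le Jan and Sznitman \cite{LJS,Bh}. They compare \eqref{NS} with the scalar equation of Montgomery-Smith \cite{MS}, whose cascade has only positive terms. For that equation a majorizing kernel is a steady state, and the minimal cascade solution issued from it equals it exactly when the cascade does not explode. Sorting the cascade by its number of branches then gives both upper bounds, through the Catalan numbers, and lower bounds. As they point out, possible cancellations prevent the lower bounds from passing to \eqref{NS}. We observe that a positive cascade occurs \emph{inside} \eqref{NS}, as a limit of complex solutions with one-sided spectrum near a stagnation line. Its majorizing kernel is the Fourier transform of a pole. Non-explosion identifies the limit, and we show that entire solutions cannot approximate it. This gives one complex datum with a slowly decaying spectrum. One datum is enough, because $K^{-1}\log E_K$ is a plurisubharmonic function of the datum and of time.

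Our second goal is to treat a classical family with very few modes. We prove that almost every vortex in the family of Taylor and Green \cite{TG} has complex singularities (Theorem~\ref{TGthm}). Along the way we show that almost every real datum in the first result has a complex multiple that blows up in finite time (Proposition~\ref{blowup}). This includes $d=2$ and needs no computer assistance.

Our third goal concerns the Euler equations. Complex singularities of particle trajectories are known for some steady flows \cite{PM}. For the velocity issued from a trigonometric polynomial, the asymptotic and numerical studies \cite{FMB,PMFB} predict that singularities arrive from infinity, at a distance proportional to $\log(1/t)$. We prove this law for almost every datum, with the exact constant and an error that is bounded on average (Theorem~\ref{eulerthm}).

Several other ingredients are borrowed. One-sided spectra were used in \cite{Ca,FMB,LS}. The reduction to a stagnation line is that of Proudman and Johnson \cite{PJ} and of E and Engquist \cite{EE}. The passage from one complex parameter to almost all real ones goes back to Hartogs, and is familiar in dynamics from the work of Herman \cite{He} and P\'erez-Marco \cite{Pe}.

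In Section~\ref{setup} we set up the cascade series and the transfer principle. Section~\ref{positive} constructs the complex datum. The results above are deduced in Section~\ref{applications}. The appendix contains the potential theory that we need.

\section{Cascade setup and transfer principle}\label{setup}

In terms of Fourier coefficients, \eqref{NS} reads
\begin{equation}\label{FNS}\tag{FNS}
\partial_tv(k)=-\nu|k|^{2\alpha}v(k)-i\sum_{p+q=k}(k\cdot v(p))\,\pi_kv(q),\qquad \pi_kb=b-\frac{k\cdot b}{|k|^2}\,k .
\end{equation}
The dot product is bilinear, so \eqref{FNS} makes sense for complex fields. We write $\|u\|^2=\sum|v(k)|^2$, and $\Pi_K$ for the projection onto the modes $|k|_\infty\le K$. The Banach space of complex, mean-zero, divergence-free fields with $\sum|v(k)|<\infty$ is denoted by $\mathcal W$. The real fields in $\Pi_N\mathcal W$ form the space $\mathcal P_N$.

\subsection{Cascade series and majorizing principle}

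We will meet \eqref{FNS} in several sets of variables, so we consider a general system
\begin{equation}\label{general}
\partial_tg(k)=-\lambda(k)g(k)+\sum_{p+q=k}B_{p,q}\big(g(p),g(q)\big),\qquad k\in\Gamma .
\end{equation}
Here $\Gamma$ is a countable additive semigroup, $g(k)\in\C^m$, the maps $B_{p,q}$ are bilinear, and the datum $g_0$ has finite support. The contribution $g_\ell$ of the cascades with $\ell$ branches is defined by $g_1=e^{-t\lambda}g_0$ and
\begin{equation}\label{branches}
g_\ell(k,t)=\int_0^te^{-(t-s)\lambda(k)}\sum_{j=1}^{\ell-1}\sum_{p+q=k}B_{p,q}\big(g_j(p,s),g_{\ell-j}(q,s)\big)\,ds .
\end{equation}
Each $g_\ell$ has finite support, is entire in $t$, and is a homogeneous polynomial of degree $\ell$ in $g_0$. We call $\sum_{\ell\ge1}g_\ell$ the \emph{cascade series}. The following estimate combines the Catalan bound of \cite{DPT} with the usual loss of radius in the Cauchy-Kovalevskaya theorem.

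\begin{lem}[Majorizing principle]\label{major}
Let $w:\Gamma\to[0,\infty)$ be subadditive, and suppose that $|B_{p,q}(a,b)|\le w(p+q)|a||b|$. Put $\|g\|_{(\sigma)}=\sum_k e^{\sigma w(k)}|g(k)|$. If $t\in\C$ satisfies $\Re(t\lambda(k))\ge0$ for all $k$, then
\[\|g_\ell(t)\|_{(1)}\le\|g_0\|_{(2)}\big(4|t|\,\|g_0\|_{(2)}\big)^{\ell-1}.\]
If also $8|t|\,\|g_0\|_{(2)}\le1$, the cascade series converges and solves \eqref{general} on the segment $[0,t]$.
\end{lem}

\begin{proof}
Let $C_1=1$ and $C_\ell=\sum_{j=1}^{\ell-1}C_jC_{\ell-j}$, so that $C_\ell\le4^{\ell-1}$. We show by induction that
\begin{equation}\label{catalan}
\|g_\ell(t)\|_{(\sigma)}\le C_\ell\,\|g_0\|_{(2)}^\ell\Big(\frac{|t|}{2-\sigma}\Big)^{\ell-1},\qquad0\le\sigma<2 .
\end{equation}
For $\ell=1$ we have the stronger bound $\|g_1\|_{(2)}\le\|g_0\|_{(2)}$. For $\ell\ge2$, put $\sigma'=\sigma+(2-\sigma)/(\ell-1)$. Since $we^{\sigma w}\le e^{\sigma'w}/(e(\sigma'-\sigma))$ and $w$ is subadditive,
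\[\|g_\ell(t)\|_{(\sigma)}\le\frac{\ell-1}{e(2-\sigma)}\int_{[0,t]}\sum_{j=1}^{\ell-1}\|g_j(s)\|_{(\sigma')}\|g_{\ell-j}(s)\|_{(\sigma')}\,|ds| .\]
This gives \eqref{catalan} for $\ell=2$. For $\ell\ge3$, insert the induction hypothesis and use $(2-\sigma')^{2-\ell}\le e(2-\sigma)^{2-\ell}$. The time integral supplies the factor $1/(\ell-1)$, and \eqref{catalan} follows. The last assertion is obtained by summing \eqref{branches} over $\ell$.
\end{proof}

\subsection{Complex data and complex time}

For $u_0\in\mathcal W$, let $T^*(u_0)\in(0,\infty]$ be the maximal time of existence of the mild solution in $\mathcal W$. This solution is smooth for $0<t<T^*$. Write \eqref{FNS} as $\partial_tu=-Lu+B(u,u)$, and let $z\mapsto u_0(z)$ be a polynomial map from $\C^n$ to $\mathcal W$. We define $\Omega$ as the set of $(z,t)\in\C^n\times\{\Re t>0\}$ for which
\begin{equation}\label{ray}
U(s)=e^{-stL}u_0(z)+t\int_0^se^{-(s-s')tL}B(U,U)(s')\,ds'
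\end{equation}
has a solution $U\in C([0,1];\mathcal W)$, and we put $u(z,t)=U(1)$. For real $t>0$, the condition $(z,t)\in\Omega$ means $t<T^*(u_0(z))$, and $u(z,t)$ is the usual solution. The next facts are standard; part (b) is the theorem of Foias and Temam \cite{FT} in our setting.

\begin{prop}\label{holo}
The following statements hold.
\begin{enumerate}[(a)]
\item The set $\Omega$ is open and connected, and $u:\Omega\to\mathcal W$ is holomorphic.
\item On each compact subset of $\Omega\cap\R^{n+1}$ one has $E_K(u(z,t))\le Ce^{-cK}$ for some $C,c>0$.
\end{enumerate}
\end{prop}

\begin{proof}
On the lattice we have $|k|^{2\alpha}\ge c|k|^2$, and hence
\begin{equation}\label{smoothing}
\|e^{-stL}B(U,U')\|_{\mathcal W}\le C(s\Re t)^{-1/2}\|U\|_{\mathcal W}\|U'\|_{\mathcal W}.
\end{equation}
So solutions of \eqref{ray} are unique, and the right side of \eqref{ray} is holomorphic in $(U,z,t)$. Its derivative in $U$ is a Volterra operator with kernel $O((s-s')^{-1/2})$, and therefore has spectral radius zero. By the implicit function theorem, $\Omega$ is open and $u$ is holomorphic.

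The map $(z,t)\mapsto(z,\theta t)$ preserves $\Omega$ for $0<\theta\le1$. By \eqref{smoothing} and the contraction principle, it sends any given compact subset of $\C^n\times\{\Re t>0\}$ into $\Omega$ when $\theta$ is small. Applying this to the segment between two points of $\Omega$ shows that $\Omega$ is connected.

For (b), note that $(\sqrt t-\sqrt s)|k|\le C+\frac\nu2(t-s)|k|^{2\alpha}$ for $0\le s\le t$. The contraction principle therefore also works in the norm $\sup_t\sum_ke^{\sqrt t|k|}|v(k,t)|$, for a time that depends only on a bound for the datum in $\mathcal W$. Restart the solution at time $t-t_1$, with $t_1>0$ small and fixed on the compact set.
\end{proof}

\subsection{From one complex parameter to almost all real ones}

The logarithm of the norm of a holomorphic map is plurisubharmonic, if we admit the constant $-\infty$. By Proposition~\ref{holo}(a), the functions
\begin{equation}\label{psh}
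\Phi_K(z,t)=K^{-1}\log E_K(u(z,t))
\end{equation}
are thus plurisubharmonic on $\Omega$ and locally bounded above, uniformly in $K\ge1$. We will apply to them the following classical facts, which are proved in the appendix.

\begin{lem}[Transfer principle]\label{transfer}
The following statements hold.
\begin{enumerate}[(a)]
\item There is an absolute constant $C_0$ such that, if $f\ge0$ is superharmonic in the disc $|\zeta-a|<2r$ and $|b-a|\le r$, then $\frac1r\int_{-r}^rf(a+x)\,dx\le C_0f(b)$.
\item Let $G\subset\C^n$ be open and connected, and let $\Phi_j$ be plurisubharmonic on $G$ and locally bounded above, uniformly in $j$. Suppose that $\liminf_j\sup_S\Phi_j>-\infty$ for some compact $S\subset G$. Then
\[\limsup_{j\to\infty}\int_{\mathcal K}|\Phi_j|\,dx<\infty\qquad\text{for every compact }\mathcal K\subset G\cap\R^n .\]
In particular, $\limsup_j\Phi_j>-\infty$ almost everywhere on $G\cap\R^n$.
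\end{enumerate}
\end{lem}

\section{A positive cascade inside the Navier-Stokes equations}\label{positive}

Until the last step of this section we take $d=2$ and $\nu=1$, and we leave the periods free. For $u=(\psi_y,-\psi_x)$, the system \eqref{NS} becomes
\begin{equation}\label{stream}
\mathcal N(\psi):=\partial_t\Delta\psi+(-\Delta)^\alpha\Delta\psi+\psi_y\Delta\psi_x-\psi_x\Delta\psi_y=0 .
\end{equation}
With $p\times q=p_1q_2-p_2q_1$, the Fourier form of this equation is
\begin{equation}\label{Fstream}
\partial_t\hat\psi(k)=-|k|^{2\alpha}\hat\psi(k)+\frac12\sum_{p+q=k}(p\times q)\frac{|p|^2-|q|^2}{|k|^2}\,\hat\psi(p)\hat\psi(q).
\end{equation}

\subsection{Majorizing kernel and non-explosion}

For $0<\eta<\xi$, define
\[h(\xi)=\kappa\,\xi^{2\alpha-2}e^{-3\xi},\qquad H(\eta|\xi)=\frac{(2\eta-\xi)^2\,h(\eta)h(\xi-\eta)}{2\,\xi^{2\alpha+1}h(\xi)},\]
where $\kappa^{-1}=\frac12\int_0^1(2s-1)^2(s-s^2)^{2\alpha-2}ds$. Then $H(\cdot|\xi)$ is a probability density on $(0,\xi)$. Consider the cascade in which a branch of frequency $\xi$ splits at rate $\xi^{2\alpha}$ into branches of frequencies $\eta$ and $\xi-\eta$, with $\eta$ drawn from $H(\cdot|\xi)$. Let $p_\ell(\xi,t)$ be the probability that there are exactly $\ell$ branches at time $t$. Then $p_1=e^{-t\xi^{2\alpha}}$, and a decomposition at the first splitting gives
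\begin{equation}\label{pl}
p_\ell(\xi,t)=\int_0^t\xi^{2\alpha}e^{-(t-s)\xi^{2\alpha}}\int_0^\xi\sum_{j=1}^{\ell-1}p_j(\eta,s)\,p_{\ell-j}(\xi-\eta,s)H(\eta|\xi)\,d\eta\,ds .
\end{equation}
The frequencies of the living branches are positive and add up to $\xi$, so their total splitting rate is at most $\xi^{2\alpha}$. Hence the cascade does not explode:
\begin{equation}\label{nonexpl}
\sum_{\ell\ge1}p_\ell(\xi,t)=1 .
\end{equation}
The stream function that corresponds to $h$ is
\begin{equation}\label{pole}
\psi_*(x,y)=-ix\int_0^\infty h(\xi)e^{i\xi y}d\xi=\frac{c_\alpha\,x}{(y+3i)^{2\alpha-1}},\qquad c_\alpha=(-1)^{\alpha+1}\kappa\,(2\alpha-2)!\ne0 .
\end{equation}
For $\alpha=1$ this is a complex translate of the classical steady solution $6x/y$.

We now approximate $\psi_*$ by periodic solutions. For $0<\delta\le\mu\le1$, let $\psi^{\delta,\mu}$ be the cascade series of \eqref{Fstream} with datum
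\begin{equation}\label{datum}
\psi_0^{\delta,\mu}(x,y)=-i\,\frac{\sin\delta x}{\delta}\sum_{\xi\in\mu\N,\ \xi\le1/\mu}\mu\,h(\xi)e^{i\xi y},\qquad\N=\{1,2,\dots\}.
\end{equation}

\begin{prop}\label{approx}
There is $t_0>0$, depending only on $\alpha$, with the following properties.
\begin{enumerate}[(a)]
\item The series $\psi^{\delta,\mu}$ and its Fourier series converge uniformly for $|\Im x|\le1/\delta$, $|\Im y|\le1$, $|t|\le4t_0$, $\Re t\ge0$. The sum solves \eqref{stream}, and its velocity is continuous in $t$ with values in $\mathcal W$.
\item Let $D=\{|t-2t_0|<t_0\}$. Then $\lim_{\mu\to0}\lim_{\delta\to0}\psi^{\delta,\mu}=\psi_*$, both limits being locally uniform in $\C\times\{|\Im y|<1\}\times D$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\psi^{\delta,\mu}=\delta^{-1}\sum\varphi(n,\xi,t)e^{i\delta nx+i\xi y}$, where $(n,\xi)$ runs over the semigroup
\[\Gamma=\{(n,\xi)\in\Z\times\mu\N:\ \mu|n|\le\xi\}.\]
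By \eqref{Fstream}, $\varphi$ solves a scalar system \eqref{general} with $\lambda=(\delta^2n^2+\xi^2)^\alpha$ and interaction coefficient
\begin{equation}\label{coef}
\frac12(n_1\xi_2-n_2\xi_1)\,\frac{|p|^2-|q|^2}{|p+q|^2},\qquad p=(\delta n_1,\xi_1),\quad q=(\delta n_2,\xi_2).
\end{equation}
Since $\delta\le\mu$, we have $p\cdot q\ge0$, so the last fraction has modulus at most $1$. With $w(n,\xi)=|n|+\xi$, the coefficient is therefore bounded by $w(n_1,\xi_1)w(n_2,\xi_2)$. Hence $g=w\varphi$ solves a system to which Lemma~\ref{major} applies. Moreover,
\[\|g_0\|_{(2)}\le\sum_{\xi\in\mu\N}\mu\,h(\xi)(1+\xi)e^{2+2\xi}\le C_*,\]
with $C_*$ independent of $\delta$ and $\mu$. Taking $t_0=1/(32C_*)$, we get
\begin{equation}\label{uniform}
\|w\varphi_\ell(t)\|_{(1)}\le C_*2^{1-\ell}\qquad\text{for }|t|\le4t_0,\ \Re t\ge0 .
\end{equation}
This proves (a).

For (b), an induction based on \eqref{coef} shows that each $\varphi_\ell$ is odd in $n$. The $\ell$-th term of $\psi^{\delta,\mu}$ is thus the finite sum
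\[i\sum_{n,\xi}\varphi_\ell(n,\xi,t)\,\frac{\sin\delta nx}{\delta}\,e^{i\xi y}.\]
By \eqref{uniform}, it is bounded by $C_*2^{1-\ell}|x|$ when $\delta|x|\le1$ and $|\Im y|\le1$. For fixed $\mu$, the coefficients $\varphi_\ell$ are continuous at $\delta=0$. Consequently $\psi^{\delta,\mu}\to xF^\mu(y,t)$ as $\delta\to0$, where
\[F^\mu=\sum_\ell\sum_{\xi}F_\ell(\xi,t)e^{i\xi y},\qquad F_\ell(\xi,t)=i\sum_nn\,\varphi_\ell(n,\xi,t)\Big|_{\delta=0},\qquad\sum_\xi e^\xi|F_\ell(\xi,t)|\le C_*2^{1-\ell}.\]

At $\delta=0$ the coefficient \eqref{coef} equals $\frac12(n_1\xi_2-n_2\xi_1)(\xi_1-\xi_2)/(\xi_1+\xi_2)$. Multiply the equation for $\varphi_\ell$ by $in=i(n_1+n_2)$ and sum over $n$. By oddness, only the terms containing $n_1n_2$ survive, and we obtain the closed system
\[\partial_tF_\ell(\xi)=-\xi^{2\alpha}F_\ell(\xi)+\frac i2\sum_{j=1}^{\ell-1}\sum_{\xi_1+\xi_2=\xi}\frac{(\xi_1-\xi_2)^2}{\xi}F_j(\xi_1)F_{\ell-j}(\xi_2).\]
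Normalize by the kernel: $F_\ell=-i\mu h\,p_\ell^\mu$. Then $p_1^\mu=p_1$ for $\xi\le1/\mu$, and the $p_\ell^\mu$ satisfy \eqref{pl} with the integral in $\eta$ replaced by its Riemann sum over $\mu\N\cap(0,\xi)$. The function $\xi^{2\alpha}H(\eta|\xi)$ extends continuously to $\{0\le\eta\le\xi\}$. By induction on $\ell$, we have $p_\ell^\mu-p_\ell\to0$ as $\mu\to0$, uniformly for bounded $\xi\in\mu\N$ and $t\in[0,4t_0]$. The bound on $F_\ell$ controls large $\xi$ and large $\ell$. So for real $y$ and $t$,
\[\lim_{\mu\to0}F^\mu(y,t)=-i\int_0^\infty h(\xi)e^{i\xi y}\sum_{\ell\ge1}p_\ell(\xi,t)\,d\xi=\psi_*(1,y),\]
by \eqref{nonexpl}. The $F^\mu$ are holomorphic and uniformly bounded on $\{|\Im y|<1\}\times D$, so Vitali's theorem completes the proof.
\end{proof}

\subsection{Persistence of the singularity}

A limit of entire functions may well have a pole outside the region of convergence. For approximate solutions of \eqref{stream}, however, the convergence spreads around the pole of $\psi_*$, because the planes $y=\mathrm{const}$ are non-characteristic.

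\begin{lem}\label{sideways}
There is no sequence of holomorphic functions $\Psi_j$ on $\C^2\times D$ such that
\begin{enumerate}[(i)]
\item $\mathcal N(\Psi_j)\to0$ locally uniformly in $\C^2\times D$, and
\item $\Psi_j\to\psi_*$ locally uniformly in $\C\times\{|\Im y|<1\}\times D$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that there is. Then $\mathcal N(\psi_*)=0$ for $|\Im y|<1$, and hence for all $y\ne-3i$. Put $t=2t_0+\varepsilon s$, where $\varepsilon>0$ is chosen below. Let $W$ be the vector of all derivatives of $\Psi_j-\psi_*$ in $(x,y,s)$ of order at most $2\alpha+1$, including order zero. We claim that
\begin{equation}\label{system}
\partial_yW=M_1\partial_xW+M_2\partial_sW+G(x,y,W)+\mathcal N(\Psi_j)\,\mathbf e .
\end{equation}
Here $M_1,M_2$ are constant matrices and $\mathbf e$ is a constant unit vector, all depending only on $\alpha$. The function $G$ is a quadratic polynomial in $W$ without constant term. Its coefficients are affine in $x$, holomorphic in $y\ne-3i$, and independent of $j$.

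Indeed, the $y$-derivative of a component of order at most $2\alpha$ is another component. The $y$-derivative of a component of top order that contains $\partial_x$ or $\partial_s$ is the $x$- or $s$-derivative of another component. For $\partial_y^{2\alpha+2}(\Psi_j-\psi_*)$ we use \eqref{stream}. Every other term of $\Delta^{\alpha+1}$ contains $\partial_x$, and the remaining terms of \eqref{stream} involve derivatives of order at most $3\le2\alpha+1$. In particular, $\varepsilon$ enters \eqref{system} only through $G$.

Let $b$ bound the norms of $M_1$ and $M_2$, and put $R=1+6\pi b$. Choose $\varepsilon$ with $2R\varepsilon<t_0$. For $f=\sum f_{mn}x^ms^n$, define $|f|_r=\sum|f_{mn}|r^{m+n}$. This norm is submultiplicative, and
\[|\partial_xf|_r+|\partial_sf|_r=\partial_r|f|_r .\]
For $r\le R$ it is controlled by the supremum of $|f|$ over $|x|,|s|\le2R$.

Parametrize the circle $|y+3i|=3$ by arc length $\theta\in[0,6\pi]$, starting at $y=0$. Put $r(\theta)=R-b\theta\ge1$ and $m_j(\theta)=|W(\cdot,y(\theta),\cdot)|_{r(\theta)}$. This function is Lipschitz. By \eqref{system}, for almost every $\theta$,
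\[m_j'\le|\partial_yW|_r-b\,\partial_r|W|_r\le C(m_j+m_j^2)+|\mathcal N(\Psi_j)|_R,\]
with $C$ independent of $j$. The last term tends to zero uniformly in $\theta$ by (i), and $m_j(0)\to0$ by (ii). Gronwall's inequality, applied as long as $m_j\le1$, gives $m_j\to0$ uniformly on $[0,6\pi]$.

Thus $\Psi_j(1,y,2t_0)\to\psi_*(1,y)$ uniformly on the circle. Since $\Psi_j$ is entire in $y$,
\[0=\oint(y+3i)^{2\alpha-2}\,\Psi_j(1,y,2t_0)\,dy\longrightarrow2\pi i\,c_\alpha\ne0 ,\]
which is absurd.
\end{proof}

Allowing a residual in (i) lets us apply the lemma to Fourier truncations, in the spirit of Ostrowski's overconvergence theorem. This yields a lower bound at every large $K$. We return to a general torus $\T$ and a general $\nu>0$.

\begin{prop}\label{seed}
There are a complex trigonometric polynomial $u_0^*\in\mathcal W$, numbers $t_*,M>0$, and a closed disc $D_*$ in the half-disc $\{|t|<t_*,\ \Re t>0\}$ with the following properties. The cascade series $u^*$ of $u_0^*$ converges in $\mathcal W$, uniformly on the half-disc, and
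\begin{equation}\label{seedbound}
\sup_{t\in D_*}E_K(u^*(t))\ge e^{-MK}\qquad\text{for all large }K .
\end{equation}
The degree of $u_0^*$ depends only on $\alpha,a_1,a_2$.
\end{prop}

\begin{proof}
By Proposition~\ref{approx}, we can choose $\delta_j\le\mu_j$ with $\mu_j/\delta_j\in(a_2/a_1)\N$ such that $\psi_j=\psi^{\delta_j,\mu_j}$ tends to $\psi_*$ locally uniformly in $\C\times\{|\Im y|<1\}\times D$. Let $u_j$ be the velocity of $\psi_j$, and put $e_{j,K}=\sup_{t\in\overline D}E_K(u_j(t))^{1/2}$. We claim that
\begin{equation}\label{claim}
\liminf_{K\to\infty}K^{-1}\log e_{j,K}>-\infty\qquad\text{for some }j .
\end{equation}

Suppose not, and fix $j$. The function $\mathcal N(\Pi_K\psi_j)$ is a trigonometric polynomial with frequencies $|k|_\infty\le2K$, and it equals $\mathcal N(\Pi_K\psi_j)-\mathcal N(\psi_j)$. For $t$ in a compact subset of $D$, its coefficients are bounded by $CK^{2\alpha+2}e_{j,K}$, with $C$ independent of $K$. For the linear terms this follows from Cauchy's estimate in $t$. The nonlinear term is $-\operatorname{curl}\operatorname{div}(u\otimes u)$, and
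\[\|u_j\otimes u_j-\Pi_Ku_j\otimes\Pi_Ku_j\|_{L^1}\le C\|u_j\|\,e_{j,K}.\]
Along a subsequence of $K$, the numbers $e_{j,K}$ decay faster than any exponential. Along that subsequence, $\mathcal N(\Pi_K\psi_j)\to0$ locally uniformly in all of $\C^2\times D$. Also $\Pi_K\psi_j\to\psi_j$ uniformly on the set in Proposition~\ref{approx}(a). A diagonal sequence $\Psi_j=\Pi_{K_j}\psi_j$ then contradicts Lemma~\ref{sideways}. This proves \eqref{claim}.

For $j$ as in \eqref{claim} and $\Lambda=a_1/\delta_j$, put
\[u^*(x_1,x_2,t)=\nu\Lambda^{2\alpha-1}u_j(\Lambda x_1,\Lambda x_2,\nu\Lambda^{2\alpha}t).\]
This field solves \eqref{NS} with viscosity $\nu$, and its frequencies lie in $a_1\Z\times a_2\Z$. If $d>2$, we append zero components.
\end{proof}

\section{Applications}\label{applications}

We now combine the transfer principle with lower bounds for special complex data.

\subsection{The exponential law for real solutions}

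Fix $N_0=N_0(\alpha,a_1,a_2)$ such that $u_0^*\in\Pi_{N_0}\mathcal W$. Let $V$ be any finite-dimensional space of real fields with $\mathcal P_{N_0}\subset V\subset\mathcal W$, for example $V=\mathcal P_N$ with $N\ge N_0$. We equip $V$ with Lebesgue measure and put
\[\mathcal D=\{(u_0,t):\ u_0\in V,\ 0<t<T^*(u_0)\}.\]
For $d=2$ this is all of $V\times(0,\infty)$.

\begin{thm}\label{main}
Let $d\ge2$, $\nu>0$ and $\alpha\in\N$. For every compact set $\mathcal K\subset\mathcal D$ of positive measure there are $C,c>0$ such that, for all large $K$, the averages over $\mathcal K$ satisfy
\begin{equation}\label{law}
e^{-CK}\le\exp\big\langle\log E_K(u(t))\big\rangle\le\big\langle E_K(u(t))\big\rangle\le e^{-cK}.
\end{equation}
Moreover, $\rho(u(t))$ is locally integrable on $\mathcal D$. In particular, for almost every $u_0\in V$,
\[0<\rho(u(t))<\infty\qquad\text{for almost every }t\in(0,T^*(u_0)).\]
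\end{thm}

\begin{proof}
Identify $V$ with $\R^n$ and its complexification with $\C^n$, so that $\mathcal D=\Omega\cap\R^{n+1}$. The real and imaginary parts of $u_0^*$ belong to $V$. The cascade series of $u_0^*$ provides solutions of \eqref{ray}, so $S=\{u_0^*\}\times D_*$ is a compact subset of $\Omega$. By \eqref{seedbound}, the functions $\Phi_K$ in \eqref{psh} satisfy $\sup_S\Phi_K\ge-M$ for large $K$. Lemma~\ref{transfer}(b) gives
\begin{equation}\label{L1}
\limsup_{K\to\infty}\int_{\mathcal K}|\Phi_K|\,du_0\,dt<\infty .
\end{equation}
This is the first inequality in \eqref{law}. The second is Jensen's inequality. The third, and the positivity of $\rho$, follow from Proposition~\ref{holo}(b). Finally, $\rho(u(t))\le\frac12\liminf_K|\Phi_K|$, which is integrable over $\mathcal K$ by \eqref{L1} and Fatou's lemma.
\end{proof}

\begin{rem}
The proof does not compute $N_0$, and it does not identify the exceptional null set. It gives the order of $\log E_K$, but no asymptotic formula for $E_K$.
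\end{rem}

\subsection{Blowup of complex solutions}

The example of Section~\ref{positive} also shows that the expansion of a typical solution in powers of its amplitude has a finite radius of convergence. This forces blowup.

\begin{prop}\label{blowup}
For almost every $u_0\in V$ and every $T>0$, there is $A\in\C$ with $T^*(Au_0)\le T$.
\end{prop}

\begin{proof}
It suffices to treat one value of $T$ at a time, and then let $T$ run through $1,\frac12,\frac13,\dots$. Apply Lemma~\ref{transfer}(b) in the single variable $t$, on the half-disc of Proposition~\ref{seed}. It provides a real time $0<t<\min(T,t_*)$ at which $u^*(t)$ is not entire.

Expand the holomorphic map $z\mapsto u(z,t)$ at $z=0$ into homogeneous polynomials $u_\ell(z)$. By Cauchy's estimates, the plurisubharmonic functions $\ell^{-1}\log\|u_\ell(z)\|$ are locally bounded above on $\C^n$, uniformly in $\ell$. The fields $u_\ell(u_0^*)$ are the terms of the cascade series of $u^*(t)$, and they have degree at most $\ell N_0$. Their sum is not entire, so $\limsup_\ell\ell^{-1}\log\|u_\ell(u_0^*)\|>-\infty$. By Lemma~\ref{transfer}(b), applied along a subsequence, the same holds with almost every $u_0\in V$ in place of $u_0^*$.

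For such $u_0$, the series $\sum_\ell A^\ell u_\ell(u_0)$ has a finite radius of convergence. If $T^*(Au_0)>T$ for all $A\in\C$, it would be the Taylor series of the entire map $A\mapsto u(Au_0,t)$.
\end{proof}

\subsection{The Taylor-Green vortices}

Let $d=3$ and $X_i=a_ix_i$. Up to a translation, the data of Taylor and Green \cite{TG} are
\begin{equation}\label{TGdata}
u_0=\big(A_1\sin X_1\cos X_2\cos X_3,\ A_2\cos X_1\sin X_2\cos X_3,\ A_3\cos X_1\cos X_2\sin X_3\big),
\end{equation}
where $A_1a_1+A_2a_2+A_3a_3=0$. This family has too few modes for Theorem~\ref{main} to apply. We compensate by letting the periods become complex.

\begin{thm}\label{TGthm}
Let $\nu>0$, $\alpha\in\N$ and $a_3>0$. For almost every $(a_1,a_2)\in(0,\infty)^2$ and almost every $(A_1,A_2)\in\R^2$, the solution with datum \eqref{TGdata} satisfies $\rho(u(t))<\infty$ for almost every $t\in(0,T^*)$.
\end{thm}

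\begin{proof}
By scaling we may take $a_3=1$. In the variables $X$ and $U=(a_1u_1,a_2u_2,u_3)$, the system \eqref{FNS} keeps its form, with $k\in\Z^3$ and with $|k|^2$ and $\pi_k$ replaced by
\[Q=k\cdot k_\varepsilon,\qquad b\mapsto b-\frac{k\cdot b}{Q}\,k_\varepsilon,\qquad\text{where }k_\varepsilon=(\varepsilon_1k_1,\varepsilon_2k_2,k_3),\quad\varepsilon_i=a_i^2 .\]
Consider the one-sided datum
\begin{equation}\label{onesided}
U_0=(\sin X_1\cos X_2,\ \cos X_1\sin X_2,\ 2i\cos X_1\cos X_2)\,e^{iX_3}.
\end{equation}
Its cascade lives on $\Gamma=\{k_3\ge1,\ |k_1|,|k_2|\le k_3\}$, and the $m$-th term $U^{(m)}(\varepsilon,t)$ is supported on $k_3=m$.

Fix $R>0$, and let $\varepsilon$ vary in a thin convex neighborhood $G\subset\C^2$ of $[0,R]^2$. On $\Gamma$ the ratio $Q/k_3^2$ stays close to the interval $[1,1+2R]$. Hence $\Re Q^\alpha\ge0$ and the projections are uniformly bounded. Lemma~\ref{major}, with $w$ a multiple of $k_3$, shows that the holomorphic functions $\varepsilon\mapsto U^{(m)}(\varepsilon,t)$ satisfy
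\begin{equation}\label{TGupper}
\|U^{(m)}(\varepsilon,t)\|\le C^m\qquad\text{for }\varepsilon\in G,\ 0\le t\le1 .
\end{equation}

Next we bound $U^{(m)}(0,1)$ from below, computing with formal series in $e^{iX_3}$. At $\varepsilon=0$ the projection changes only the third component, so
\[\partial_tU_1+\nu(-\partial_3^2)^\alpha U_1+U\cdot\nabla U_1=0,\qquad\operatorname{div}U=0 .\]
The datum and the system are invariant under the reflections in $X_1$ and in $X_2$, and under the exchange of these variables. On the axis $X_1=X_2=0$ we therefore have $U_1=U_2=0$, $\partial_1U_2=0$, $\partial_1U_1=\partial_2U_2=:s$ and $\partial_3U_3=-2s$. Differentiating the equation in $X_1$ gives
\[\partial_ts+\nu(-\partial_3^2)^\alpha s+s^2+U_3\partial_3s=0 .\]
For $s=\sum_{m\ge1}s_me^{imX_3}$, this means $s_1=e^{-\nu t}$ and
\[s_m'=-\nu m^{2\alpha}s_m+\sum_{j+l=m}\Big(\frac jl+\frac lj-1\Big)s_js_l,\qquad s_m(0)=0\quad(m\ge2).\]
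All the interaction coefficients are at least $1$, so this is again a positive cascade.

As in \cite{MS,DPT}, we keep only the balanced splittings. Let $b_m$ be the minimum of $s_m$ on $[1-1/m,1]$. For $m\ge2$ take $j=\lceil m/2\rceil$ and $l=\lfloor m/2\rfloor$, which lie in $[m/3,2m/3]$. Integrating over the last $1/(2m)$ units of time, we get
\[b_m\ge b_jb_l\int_0^{1/(2m)}e^{-\nu m^{2\alpha}\tau}d\tau\ge c\,m^{-2\alpha}b_jb_l,\qquad c=\tfrac12e^{-\nu/2}.\]
Since $jl\ge2m^2/9$, the numbers $\tilde b_m=c(2/9)^{2\alpha}m^{-2\alpha}b_m$ satisfy $\tilde b_m\ge\tilde b_j\tilde b_l$. Hence $\tilde b_m\ge\tilde b_1^{\,m}$. As $s_m\le Cm^2\|U^{(m)}\|$, we conclude that $\liminf_mm^{-1}\log\|U^{(m)}(0,1)\|>-\infty$.

By \eqref{TGupper} and Lemma~\ref{transfer}(b), and since $R$ is arbitrary,
\[\limsup_{m\to\infty}m^{-1}\log\|U^{(m)}(\varepsilon,1)\|>-\infty\]
for almost every real $(a_1,a_2)$. Fix such a pair. For small $\theta>0$, the series $\sum\theta^mU^{(m)}$ solves the system on $[0,1]$ with datum $\theta U_0$, and it is not entire at $t=1$.

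On this fixed torus, consider the polynomial family
\[u_0(\beta,\gamma)=\big(\sin X_1\cos X_2\,g'(X_3),\ \beta\cos X_1\sin X_2\,g'(X_3),\ -(a_1+\beta a_2)\cos X_1\cos X_2\,g(X_3)\big),\]
where $g=\gamma_1\sin X_3+\gamma_2\cos X_3$ and $(\beta,\gamma)\in\C^3$. The choice $\beta=a_1/a_2$, $g=\theta e^{iX_3}/(ia_1)$ corresponds to $\theta U_0$. At that point and $t=1$, a subsequence of the functions \eqref{psh} is bounded below. By Lemma~\ref{transfer}(b), $\rho(u(t))<\infty$ for almost every real $(\beta,\gamma,t)\in\Omega$. For real parameters, $u_0(\beta,\gamma)$ is a translate of \eqref{TGdata} with $(A_1,A_2)=\pm(|\gamma|,\beta|\gamma|)$. Translations do not change $\rho$, and the theorem follows.
\end{proof}

\begin{rem}
The theorem does not decide any single member of the family. In particular, it leaves open the symmetric vortex $a_1=a_2=a_3$, $A_3=0$ computed in \cite{Br}.
\end{rem}

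\subsection{The short-time law for the Euler equations}\label{euler}

Now let $\nu=0$ and $a_1=\dots=a_d=1$. No restriction on the degree is needed here.

\begin{thm}\label{eulerthm}
Let $d\ge2$ and $N\in\N$. For almost every $u_0\in\mathcal P_N$ there are $C,\tau_0>0$ such that the solution of the Euler equations satisfies
\[\frac1\tau\int_0^\tau\Big|\rho(u(t))-\frac1N\log\frac1t\Big|\,dt\le C\qquad\text{for all }0<\tau\le\tau_0 .\]
\end{thm}

\begin{proof}
Apply Lemma~\ref{major} with $\lambda=0$ and $w=|k|$. The cascade series is $u(t)=\sum_\ell t^{\ell-1}u_\ell(u_0)$, where $u_\ell(u_0)$ has degree at most $\ell N$ and $\|u_\ell(u_0)\|\le R^\ell$, with $R=4\|u_0\|_{(2)}$. For $|t|<1/(2R)$, the function
\[F_\ell(t)=t^{1-\ell}(I-\Pi_{\ell N-1})u(t)=(I-\Pi_{\ell N-1})\sum_{j\ge\ell}t^{j-\ell}u_j(u_0)\]
is holomorphic, with norm at most $2R^\ell$. So $f_\ell=\log(2R)-\ell^{-1}\log\|F_\ell\|$ is nonnegative and superharmonic, or identically $+\infty$. Since $E_K$ is monotone in $K$, definition \eqref{tail} gives
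\[N\rho(u(t))=\log\frac1t-\log(2R)+\liminf_{\ell\to\infty}f_\ell(t),\qquad0<t<\frac1{2R}.\]
By Fatou's lemma and Lemma~\ref{transfer}(a), for $\tau\le1/(4R)$,
\[\frac1\tau\int_0^\tau\liminf_\ell f_\ell(t)\,dt\le C_0\liminf_\ell f_\ell(0).\]
It remains to show that the right side is finite for almost every $u_0$. By Lemma~\ref{transfer}(b), it suffices to find a compact set $S$ of complex data in $\Pi_N\mathcal W$ such that
\begin{equation}\label{eulerseed}
\sup_{z\in S}\|(I-\Pi_{\ell N-1})u_\ell(z)\|\ge c\,9^{-\ell}\qquad\text{for all odd }\ell\ge3 .
\end{equation}

We may take $d=2$. Let $p=(1,N)$, $q=(-1,N)$ and $r=(0,N)$, and let $z_\zeta$ have stream function
\[-e^{ip\cdot x}+e^{iq\cdot x}+\zeta e^{ir\cdot x},\qquad\zeta\in\C .\]
The flow $z_0$ is steady because $|p|=|q|$. The derivative of the solution $\hat\psi$ in $\zeta$ at $\zeta=0$ is supported on the modes $k=r+jp+lq$ with $j,l\ge0$. Denote its values by $\theta_{j,l}(t)$, with $\theta_{j,l}=0$ if an index is negative. We have $p\times k=N(2l+1)$ and $q\times k=-N(2j+1)$. The inviscid form of \eqref{Fstream} thus gives $\theta_{0,0}=1$ and, with zero initial values for $j+l\ge1$,
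\[\theta_{j,l}'=N(2l+1)\frac{|k-p|^2-|p|^2}{|k|^2}\,\theta_{j-1,l}+N(2j+1)\frac{|k-q|^2-|p|^2}{|k|^2}\,\theta_{j,l-1}.\]
So $\theta_{m,m}(t)$ equals $t^{2m}/(2m)!$ times a sum, over the monotone lattice paths from $(0,0)$ to $(m,m)$, of products of these coefficients.

The first step of every path has coefficient $-N/(1+4N^2)$. At step $n=j+l\ge2$ the fraction is at least $(n^2-2)/(2(n+1)^2)\ge1/9$. Hence all paths contribute with the same sign. On the path that raises $j$ and $l$ alternately, the factor $2l+1$ or $2j+1$ at step $n$ is at least $n$. Therefore
\[|\theta_{m,m}(t)|\ge c\,9^{-2m}|t|^{2m}.\]
This coefficient belongs to the mode $k=(0,\ell N)$ of $\partial_\zeta u_\ell(z_\zeta)|_{\zeta=0}$, where $\ell=2m+1$. Cauchy's estimate in $\zeta$ yields \eqref{eulerseed} with $S=\{z_\zeta:|\zeta|=1\}$.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{transfer}]
For (a), we may take $a=0$ and $r=1$. By the Riesz decomposition \cite{Ra}, $f=f_0+\int\mathcal G(\cdot,\zeta)\,dm(\zeta)$, where $f_0\ge0$ is harmonic, $m\ge0$ is a measure, and $\mathcal G$ is the Green function of the disc of radius $2$. Harnack's inequality handles $f_0$. For the potential, the formula $\mathcal G(x,\zeta)=\log\big(|4-x\bar\zeta|/(2|x-\zeta|)\big)$ gives
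\[\int_{-1}^1\mathcal G(x,\zeta)\,dx\le C(2-|\zeta|)\le C'\,\mathcal G(b,\zeta)\qquad\text{for }|b|\le1,\ |\zeta|<2 .\]

For (b), it is enough to prove the bound along a further subsequence of any given subsequence. So we may assume that $\Phi_j(b_j)$ is bounded below for some points $b_j\to b_*\in S$. Call $a\in G$ \emph{good} if $\liminf_j\sup_O\Phi_j>-\infty$ for every neighborhood $O$ of $a$. Then $b_*$ is good.

Let $r(a)=\min\{1,\frac13\operatorname{dist}_\infty(a,\partial G)\}$, and let $P(a)$ be the open polydisc with center $a$ and radius $r=r(a)$. Choose a constant $A$ with $\Phi_j\le A$ on the polydisc of radius $2r$. Applying (a) to $A-\Phi_j$ in one variable after another, we obtain
\[\int_{[-r,r]^n}\big(A-\Phi_j(a+x)\big)\,dx\le(C_0r)^n\Big(A-\sup_{P(a)}\Phi_j\Big).\]
If $P(a)$ contains a good point, the right side is bounded for large $j$. The bound on the left side then shows that $a$ is good. Since $r$ is continuous and positive, the set of good points is both open and closed in $G$. It is therefore all of $G$, and the left side is bounded for large $j$ at every $a\in G$. Finitely many cubes with real centers cover $\mathcal K$, which proves the integral bound. The last assertion follows from Fatou's lemma.
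\end{proof}

\end{document}
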